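\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand\bC{{\mathbb C}}
\newcommand\bH{{\mathbb H}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cP{{\mathcal P}}
\newcommand\al{\alpha}
\newcommand\ep{\epsilon}
\newcommand\om{\omega}
\newcommand\la{\lambda}
\newcommand\wti[1]{{\widetilde{#1}}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newcommand\cc{{\mathbf c}}
\newcommand\ee{{\mathsf e}}
\newcommand\PP{{\mathsf P}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\im{\operatorname{im}}
\newcommand\dom{\operatorname{dom}}
\newcommand\tr{\operatorname{tr}}
\newcommand\str{\operatorname{str}}
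\newcommand\sgn{\operatorname{sgn}}
\newcommand\fdeg{\operatorname{fdeg}}
\newcommand\ev{\operatorname{ev}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Discrete series, formal degrees and $K$-theory]{Dirac induction for graded affine Hecke algebras: discrete series, formal degrees and $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the global Dirac operators of Ciubotaru, Opdam and Trapa for the graded affine Hecke algebra of an arbitrary finite real reflection group, with arbitrary real parameters. The $L^2$-kernel of each operator is either zero or one irreducible discrete series module, lying in one half of the spinors. We give a uniform criterion for the kernel to be nonzero, which classifies the discrete series, and an $L^2$-index formula for the formal degree. We then prove that Dirac induction is an isomorphism onto the whole $K$-theory of the reduced $C^*$-algebra. These are the Hecke algebra analogues of the Atiyah--Schmid theorem and of the Connes--Kasparov isomorphism.
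\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Parthasarathy \cite{P} and Atiyah--Schmid \cite{AS} realized the discrete series of a semisimple Lie group on square integrable harmonic spinors. In their theory the kernel of the Dirac operator is irreducible or zero, a regularity condition decides which case occurs, and an index formula gives the formal degree. The Connes--Kasparov isomorphism extends the construction to the $K$-theory of the whole tempered dual.

Ciubotaru, Opdam and Trapa \cite{COT} began the corresponding theory for a graded affine Hecke algebra $\bH$, assuming a crystallographic root system and nonnegative parameters. They constructed the discrete part of the assembly map. They also defined global Dirac operators $D^\pm_E$ and showed that every discrete series module is the index of one of them. Their index is a sum over central characters, and its treatment uses the previously known theory of the discrete series. They conjectured that the kernels of $D_E^\pm$ are finite-dimensional \cite[\S6.4]{COT}, and they asked for an approach through index theory that would also explain the formal degrees \cite[\S1.1]{COT}.

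In this paper we determine the kernels, prove the index formula, and treat the full assembly map. We allow every finite real reflection group and all real parameters, and we use no classification of $\bH$-modules.

\subsection{}
Let $W$ be a finite reflection group on a Euclidean space $V$ of dimension $n$. Let $R$ be its system of unit roots, assumed to span $V$, and let $k:R\to\bR$ be a $W$-invariant function. Let $B=C(V)\rtimes W$, where $C(V)$ is the Clifford algebra, with generators $c(v)$. The simple graded $B$-modules $M=M^+\oplus M^-$ correspond to the irreducible genuine representations $E$ used in \cite{COT}; see section \ref{s:clifford}. Put
\begin{equation}\label{e:Psi}
t_\al=c(\al)s_\al,\qquad \Psi(x)=\sum_{\al\in R,\ \ip\al x>0}k_\al t_\al\qquad(x\in V).
\end{equation}
If $\{\xi_i\}$ is an orthonormal basis of $V$, the global Dirac operator takes the form
\begin{equation}\label{e:DM}
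D_M=\sum_i c(\xi_i)\partial_i-\Psi(x)\qquad\text{on }L^2(V,M).
\end{equation}
It is odd and self-adjoint, and it commutes with an action of $\bH$. For positive roots $\beta_1,\dots,\beta_m$, set
\[
\kappa(\beta_1,\dots,\beta_m)=\int_{0<t_1<\dots<t_m<1}\det\Big(\ip{\beta_i}{\beta_j}\big(\min(t_i,t_j)-t_it_j\big)\Big)^{-1/2}dt.
\]
Define a homogeneous polynomial of degree $n$ in the parameters by
\begin{equation}\label{e:P}
\PP_M(k)=(-2\pi)^{-n}\sum_{\beta_1,\dots,\beta_n>0}\kappa(\beta_1,\dots,\beta_n)\,k_{\beta_1}\cdots k_{\beta_n}\str_M(s_{\beta_1}\cdots s_{\beta_n}).
\end{equation}

\begin{theorem}\label{t:A}
For a simple graded $B$-module $M$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\ker D_M\ne0$;
\item[(b)] $D_M$ is a Fredholm operator;
\item[(c)] $\Psi(\om_j)$ is invertible on $M$ for each fundamental weight $\om_1,\dots,\om_n$;
\item[(d)] $\PP_M(k)\neq0$.
\end{enumerate}
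When they hold, $\ker D_M$ is an irreducible discrete series module of formal degree $|\PP_M(k)|$. It lies in $L^2(V,M^+)$ if $\PP_M(k)>0$, and in $L^2(V,M^-)$ if $\PP_M(k)<0$. The map $M\mapsto\ker D_M$ is a bijection from the isomorphism classes of simple graded modules with $\PP_M(k)>0$ onto those of irreducible discrete series $\bH$-modules.
\end{theorem}

Condition (c) plays the role of the regularity of the Harish-Chandra parameter. The theorem proves the conjecture of \cite{COT} in a stronger form; see Remark \ref{r:COT}.

\subsection{}
The action of $\bH$ on $L^2(V,\bC[W])$ generates a $C^*$-algebra $C^*_r(\bH)$. Its irreducible representations are exactly the irreducible tempered $\bH$-modules (Proposition \ref{p:tempered}). The Dirac element defines a class in $KK(B,C_r^*(\bH))$, and $\Ind_D$ denotes the Kasparov product with this class.

\begin{theorem}\label{t:B}
For every $W$ and every real $k$, Dirac induction is an isomorphism
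\[
\Ind_D:K_j(B)\longrightarrow K_j(C^*_r(\bH)),\qquad j=0,1.
\]
Thus $K_*(C^*_r(\bH))$ is free abelian, with one generator for each simple graded $B$-module up to change of parity.
\end{theorem}

\subsection{}
For crystallographic root systems, the discrete series and their formal degrees are known from Opdam--Solleveld \cite{OS} and from the uniform parametrization of Ciubotaru--Opdam \cite{CO}. Both rest on the Plancherel theory of affine Hecke algebras, and unitarity is obtained in \cite{S1} by reduction to those algebras. The noncrystallographic discrete series were found case by case; see Kriloff--Ram \cite{KR} and Chan--Huang \cite{CHu}. For parameters of geometric origin, the Dirac cohomology of tempered modules is studied through Springer theory in \cite{BCT,CH,Ch2}. Solleveld \cite{S2} showed by representation theoretic methods that the $K$-theory of the $C^*$-algebra of an affine Hecke algebra is independent of the parameters.

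We take two substantial facts about $\bH$ from the literature: Vogan's conjecture, proved by Barbasch--Ciubotaru--Trapa, and Chan's theorem on extensions of discrete series. Our $L^2$-model is a form of the one in \cite{HO,EOS,COT}. The operator \eqref{e:DM} is of the type studied by Callias \cite{Ca}, and Proposition \ref{p:zero} adapts an argument familiar from Gromov--Lawson \cite{GL}. The proof of Theorem \ref{t:B} uses Kasparov's dual Dirac element \cite{K}, together with Lafforgue's idea \cite{La} of conjugating by a small exponential weight.

The coefficients in \eqref{e:P} are definite integrals. We do not derive from them the product formulas known in the crystallographic case, and we do not compute the continuous part of the Plancherel measure.

\begin{notation}
Graded means $\bZ/2\bZ$-graded, $\str$ is the supertrace, and $\{a,b\}=ab+ba$. On $\wedge V_\bC$, abbreviated $\wedge V$, let $\ee(v)$ and $\iota(v)$ be exterior and interior multiplication, and put $c_\pm(v)=\ee(v)\pm\iota(v)$. Then $c_\pm(v)^2=\pm|v|^2$ and $\{c_+(u),c_-(v)\}=0$. We write $r(x)=(1+|x|^2)^{1/2}$, and $\hat x=x/r(x)$ for its gradient.
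\end{notation}

\section{Preliminaries: the Dirac element}

\subsection{The graded affine Hecke algebra}
Fix simple roots $F\subset R^+$, with dual basis $\om_1,\dots,\om_n$ and open chamber $C_+$. The algebra $\bH=\bC[W]\otimes S(V_\bC)$ of \cite{L} has the cross relations
\[
s_\al v-s_\al(v)s_\al=2k_\al\ip\al v\qquad(\al\in F,\ v\in V).
\]
Other choices of root lengths only rescale $k$. The algebra is finite over its center $S(V_\bC)^W$, which contains $\Omega=\sum\xi_i^2$. Put $\sigma_\al(x)=\sgn\ip\al x$ and
\[
T_v(x)=\sum_{\al>0}k_\al\sigma_\al(x)\ip\al v s_\al.
\]
Let $T_v$ be the value of $T_v(x)$ on $C_+$, and let $\wti v=v-T_v$. By \cite[\S2]{BCT},
\begin{equation}\label{e:rel}
w\wti vw^{-1}=\wti{wv},\qquad[\wti u,\wti v]=-[T_u,T_v],\qquad\Omega=\sum_i\wti\xi_i^{\,2}+\sum_iT_{\xi_i}^2.
\end{equation}
The first two relations give a presentation of $\bH$. Unitarity refers to the involution $w^*=w^{-1}$, $\wti v^*=-\wti v$. A finite-dimensional module is \emph{tempered} if its $S(V_\bC)$-weights $\nu$ satisfy $\Re\nu(\om_j)\le0$ for all $j$. It is a \emph{discrete series} module if these inequalities are strict.

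For $x\in wC_+$ we have $\wti v+T_v(x)=w\cdot w^{-1}(v)\cdot w^{-1}$, so these elements commute for fixed $x$. In a module on which $\bH$ acts by bounded operators, define
\[
\Phi(x)=\exp\Big(\wti x+\sum_{\al>0}k_\al|\ip\al x|s_\al\Big).
\]
This function is locally Lipschitz, and it equals $e^x$ on $\overline C_+$. It satisfies $\Phi(wx)=w\Phi(x)w^{-1}$ and, off the walls,
\begin{equation}\label{e:dPhi}
\partial_v\Phi(x)=(\wti v+T_v(x))\Phi(x)=\Phi(x)(\wti v+T_v(x)).
\end{equation}
In a unitary module $\Phi(x)^*=\Phi(-x)$. A finite-dimensional module is tempered if and only if $\Phi$ grows at most polynomially. In a discrete series module $\Phi$ decays exponentially.

\subsection{The Clifford algebra and the pin cover}\label{s:clifford}
Our conventions are $c(v)^2=-|v|^2$ and $c(v)^*=-c(v)$. In $B$ the elements $c(v)$ are odd and $W$ is even. All $B$-modules are graded and unitary, and $\Hom_B$ denotes all $B$-linear maps, even and odd. A simple module $M$ is \emph{of the first kind} if $\dim\End_B(M)=1$. Otherwise it is \emph{of the second kind}. In that case the operators on $M$ that supercommute with $B$ are spanned by $1$ and an odd self-adjoint involution $\theta$.

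Graded $B$-modules are equivalent to modules over the even part $C(V)_{\mathsf{even}}\rtimes W$. By Clifford theory the simple ones are therefore the modules $M_E$ with
\[
M_E^\pm=\bC[W]\otimes_{W'}(E\otimes S^\pm).
\]
Here $E$ runs over the irreducible genuine representations of $\wti W'$, and $\wti W'$, $W'$, $S^\pm$ are as in \cite[\S4.1]{COT}. Change of parity corresponds to the involution $\operatorname{Sg}$ defined there.

The $t_\al$ in \eqref{e:Psi} are odd self-adjoint involutions that anticommute with $c(V)$. We have $t_{-\al}=-t_\al$ and
\[
w\Psi(x)w^{-1}=\Psi(wx),\qquad t_\al\Psi(x)t_\al=-\Psi(s_\al x).
\]
Let $R_x=R\cap x^\perp$, and let $\Psi_x$ be the function \eqref{e:Psi} for $R_x$. If each root outside $R_x$ has the same sign at $y$ as at $x$, then
\begin{equation}\label{e:split}
\Psi(y)=\Psi(x)+\Psi_x(y),\qquad\{\Psi(x),\Psi_x(y)\}=0.
\end{equation}
Taking $x$ generic on a wall shows that $\Psi(y)^2$ has the same value $\cc$ on all chambers. Hence $\cc$ is central in $B$.

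\begin{definition}
A $B$-module $M$ is \emph{regular} if $\Psi(x)$ is invertible on $M$ for all $x\ne0$.
\end{definition}

By \eqref{e:split}, $\Psi(y)^2\ge\Psi(\om_j)^2$ whenever $\om_j$ lies in the closure of the face containing $y$. So regularity is equivalent to condition (c) of Theorem \ref{t:A}.

\subsection{Vogan's conjecture}
For an $\bH$-module $X$, put $\cK(X)=B\otimes_{\bC[W]}X=C(V)\otimes X$. The Dirac element acts on it by the odd $B$-linear map
\[
\cD_X(b\otimes u)=\sum_ib\,c(\xi_i)\otimes\wti\xi_iu.
\]
The formula of \cite[Theorem 3.5]{BCT} for its square reads
\begin{equation}\label{e:square}
\cD_X^2=\cc-\Omega.
\end{equation}
Indeed, let $\Psi'$ be the grading operator followed by the value of $\Psi$ on $C_+$. Then $\Psi'$ anticommutes with $\cD_X$ and has square $-\cc$. On $C(V)\otimes X$, the sum $\cD_X+\Psi'$ is given by the formula for $\cD_X$ with $\xi_i$ in place of $\wti\xi_i$, so its square is $-\Omega$.

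If $X$ is unitary, then $\cD_X$ is self-adjoint, and the Dirac cohomology is the $B$-module $H_D(X)=\ker\cD_X$.

Let $\bH\otimes C(V)$ act on $\cK(X)$, with $C(V)$ acting through right multiplications. The diagonal element $s_\al\otimes\al$ then acts as $t_\al$ times the grading operator. In these terms Vogan's conjecture is the following statement. It holds without integrality assumptions on $R$; see also \cite{C}.

\begin{theorem}[{\cite[Theorem 4.2]{BCT}, \cite[\S3.3]{COT}}]\label{t:vogan}
For each $z\in Z(\bH)$ there exist an even central element $\zeta(z)\in B$ and $a\in\bH\otimes C(V)$ such that $z=\zeta(z)+\cD_Xa+a\cD_X$ on $\cK(X)$, for every $X$.
\end{theorem}

\subsection{Extensions}
The next result is proved algebraically, for all finite reflection groups and all parameters.

\begin{theorem}[{\cite[\S3.4 and Theorem 1.2]{Ch1}}]\label{t:chan}
\begin{enumerate}
\item $\Ext^\bullet_\bH(X,Y)$ is the cohomology of $\Hom_W(X,\wedge^\bullet V\otimes Y)$ for the differential
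\[
\partial\phi=\sum_i\ee(\xi_i)(\wti\xi_i\phi-\phi\wti\xi_i).
\]
\item If $Y$ is irreducible tempered and $X$ is an irreducible discrete series module, then $\Ext^i_\bH(Y,X)=0$ unless $i=0$ and $Y\cong X$.
\end{enumerate}
\end{theorem}

\section{The regular representation}

\subsection{An $L^2$-model}
Let $M$ be a finite-dimensional unitary $W$-module, and let $H^s$ denote the Sobolev spaces of $M$-valued functions on $V$. Let $\delta_\al$ be Lebesgue measure on $\al^\perp$, so that $\partial_v\sigma_\al=2\ip\al v\delta_\al$. Define
\begin{gather*}
\la(w)f(x)=wf(w^{-1}x),\qquad\nabla_v=\partial_v-\sum_{\al>0}k_\al\ip\al v\sigma_\al\la(s_\al),\\
L=-\Delta+2\sum_{\al>0}k_\al\delta_\al s_\al.
\end{gather*}
Elements of $W$ written without $\la$ act on the values of a function. For a $W$-equivariant linear map $\gamma:V\to\End M$, put
\[
D_\gamma=\sum_i\gamma(\xi_i)\big(\partial_i-T_{\xi_i}(x)\big).
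\]
If $M$ is a $B$-module and $\gamma=c$, this is $D_M$. The operators $\nabla_v$ and $D_\gamma$ map $H^1$ to $L^2$ and $L^2$ to $H^{-1}$, and $\nabla_v$ is skew-symmetric.

\begin{lemma}\label{l:identities}
As maps $H^1\to H^{-1}$, the operators $\la(w)$, $\nabla_v$, $-L$ satisfy the relations \eqref{e:rel} for $w$, $\wti v$, $\Omega$. Moreover $D_\gamma$ commutes with $\la(w)$ and $\nabla_v$, and $D_M^2=L+\cc$.
\end{lemma}

\begin{proof}
The equivariance statements are clear. By density we may test the other identities on $f\in C_c^\infty$. Each side is then the sum of a function and a measure on the walls.

The map $f\mapsto(w\mapsto\la(w)f|_{C_+})$ identifies the smooth functions off the walls with the coinduced module $\Hom_{S(V_\bC)}(\bH,C^\infty(C_+,M))$. In this module $\wti v$ acts as $\nabla_v$: this is clear on $C_+$, and follows elsewhere by equivariance. The element $\Omega$ acts as $\Delta$. The operator $D_\gamma$ is induced by a constant coefficient operator on $C_+$, so it commutes with $\bH$. Also $D_M^2=-\Delta+\cc$ on each chamber, because $\Psi$ anticommutes with $c(V)$. Thus the function parts agree.

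A measure appears only when a derivative falls on some $\sigma_\al$, and $\delta_\al\la(s_\al)=\delta_\al s_\al$. The measure part of $\nabla_u\nabla_v$ is therefore $-2\sum k_\al\ip\al u\ip\al v\delta_\al s_\al$. That of both $D_\gamma\nabla_v$ and $\nabla_vD_\gamma$ is $-2\sum k_\al\ip\al v\delta_\al\gamma(\al)s_\al$. That of $D_M^2$ is $2\sum k_\al\delta_\al s_\al$. The lemma follows.
\end{proof}

\begin{proposition}\label{p:model}
The operator $L$ is self-adjoint and bounded below, with form domain $H^1$.
\begin{enumerate}
\item The operators $\la(w)$, $\nabla_v$, $D_\gamma$ commute with bounded Borel functions of $L$. They preserve $\cH^\infty=\bigcap_j\dom L^j$, which is a pre-unitary $\bH$-module with $\Omega=-L$.
\item For large $j$, $\dom L^j$ embeds continuously in the bounded Lipschitz functions.
\item On a spectral subspace $K$ of $L$ for a bounded set, $\bH$ acts by bounded operators, and
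\begin{equation}\label{e:eval}
f(x)=(\Phi(x)f)(0)\qquad(f\in K).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Since $M$ is a $W$-summand of $B\otimes_{\bC[W]}M$, we may assume for the statements about $L$ and $\nabla_v$ that $M$ is a $B$-module. Then $D=D_M$ is a bounded perturbation of the Euclidean Dirac operator. It is self-adjoint on $H^1$, and $L=D^2-\cc$.

Let $f\in H^1$ and $g=(D\pm i)^{-1}f$. Lemma \ref{l:identities} gives $(D\pm i)\nabla_vg=\nabla_vf\in L^2$, so $\nabla_vg\in H^1$. Thus $\nabla_v$ commutes with the resolvent of $D$, and so with functions of $D$ and of $L$. This gives the action of $\bH$ on $\cH^\infty$. Now let $f,g\in\cH^\infty$. By Lemma \ref{l:identities}, $\ip{D_\gamma hf}g=\ip{D_\gamma f}{h^*g}$ for the generators $h$ of $\bH$, hence for all $h$. The case $h=\Omega$ completes (1).

On the chamber containing $x$, the element $\wti v+T_v(x)\in\bH$ acts as $\partial_v$. So $\dom L^j$ maps continuously into $H^{2j}$ of each chamber. Functions in $H^1$ have equal traces on the two sides of a wall, and (2) follows from the Sobolev embedding.

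In (3), boundedness follows from (1). For $x$ off the walls, the function $t\mapsto(\Phi(x)^{-t}f)(tx)$ has derivative zero for $t>0$, where $\Phi(x)^{-t}=\Phi(tx)^{-1}$. Applying this to $\Phi(x)f$ gives \eqref{e:eval}, which extends to all $x$ by continuity.
\end{proof}

Conversely, let $\bH$ act on $X$ by bounded operators, and let $\phi:X\to M$ be a bounded $W$-map. By \eqref{e:dPhi}, the functions $f^\phi_u(x)=\phi(\Phi(x)u)$ satisfy
\begin{equation}\label{e:coeff}
\la(w)f^\phi_u=f^\phi_{wu},\qquad\nabla_vf^\phi_u=f^\phi_{\wti vu},\qquad D_Mf^\phi_u(x)=\sum_ic(\xi_i)\phi(\wti\xi_i\Phi(x)u).
\end{equation}

\subsection{The reduced $C^*$-algebra}
Fix $\mu$ with $L+\mu\ge1$ on $L^2(V,\bC[W])$, and put $G=(L+\mu)^{-1}$.

\begin{definition}
Let $\cA$ be the $*$-algebra generated by the bounded operators $\la(w)G$ and $\nabla_vG$ on $L^2(V,\bC[W])$. Its norm closure is $A=C^*_r(\bH)$.
\end{definition}

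The algebra $A$ acts on every $L^2(V,M)=L^2(V,\bC[W])\otimes_{\bC[W]}M$, and we write $\la$ for this action as well. In an irreducible representation of $A$, the central element $G$ is a positive scalar. Such a representation is therefore a unitary $\bH$-module with a central character, and so it is finite-dimensional.

\begin{proposition}\label{p:tempered}
\begin{enumerate}
\item $\Phi(x)$ is a multiplier of $A$, and $\|\Phi(x)\|\le C(1+|x|)^{|R^+|}$.
\item The irreducible representations of $A$ are exactly the irreducible tempered $\bH$-modules. In particular these modules are unitary.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) It suffices to prove the bound for $x\in\overline C_+$, uniformly on the bounded spectral subspaces of $L$. There the element $x\in\bH$ acts as $\partial_x+N$, where
\[
N=\sum_{\al>0}k_\al\ip\al x(1-\sigma_\al)\la(s_\al).
\]
So $e^x$ is given by the Dyson series in $N$ and the unitary translations $f\mapsto f(\cdot+tx)$, $t\ge0$. Let $\ell(y)$ be the number of positive roots that are negative at $y$. If $f$ is supported where $\ell\ge j$, then so are these translates of $f$. The function $Nf$ is supported where $\ell\ge j+1$, because $\ell(s_\al y)<\ell(y)$ when $\al>0$ and $\ip\al y<0$. Hence the series stops after $|R^+|$ factors $N$, and $\|N\|\le C|x|$.

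(2) By (1), irreducible representations of $A$ are tempered. Conversely, let $Y$ be irreducible tempered, with any $W$-invariant inner product. For $\ep>0$ define $J_\ep:Y\to H^1(V,Y)$ by $J_\ep u=e^{-\ep r}\Phi(\cdot)u$. By \eqref{e:coeff},
\begin{equation}\label{e:J}
\la(w)J_\ep=J_\ep w,\qquad(\nabla_v+\ep\ip{\hat x}v)J_\ep=J_\ep\wti v.
\end{equation}
Rescale $J_\ep$ to have norm one as a map to $L^2$, and let $\ep\to0$ along a sequence on which $J_\ep^*J_\ep$ converges. The limit is a nonzero invariant positive semidefinite form on $Y$. It is definite because $Y$ is irreducible.

From \eqref{e:J} and \eqref{e:rel}, $(L+\mu)J_\ep=J_\ep(\mu-\Omega)+O(\ep)$ in $H^{-1}$. Hence $\mu-\Omega\ge1$ on $Y$, and $GJ_\ep=J_\ep(\mu-\Omega)^{-1}+O(\ep)$ in $H^1$. So $\la(a)J_\ep-J_\ep a\to0$ for each polynomial $a$ in the generators of $\cA$. The norm of $a$ on $Y$ is therefore at most its norm in $A$.
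\end{proof}

\section{Dirac induction (analytic version)}

\subsection{Dirac cohomology of discrete series modules}

\begin{proposition}\label{p:ext}
Let $X$ and $Y$ be irreducible unitary $\bH$-modules. Then
\[
\dim\Hom_B(H_D(X),H_D(Y))\le\sum_i\dim\Ext^i_\bH(X,Y).
\]
If $\Omega$ takes the same value on $X$ and $Y$, the two sides have the same parity.
\end{proposition}

\begin{proof}
If the values of $\Omega$ differ, the left side vanishes by \eqref{e:square}. Assume they agree. On $\Hom_B(\cK(X),\cK(Y))$ put $\mathbf d\phi=\cD_Y\phi-(-1)^{\deg\phi}\phi\cD_X$. Then $\mathbf d^2=0$ by \eqref{e:square}.

Decompose $\cK(X)$ and $\cK(Y)$ into eigenspaces of $\cc$. Maps between different eigenspaces vanish. On the part where $\cc=\Omega$ we have $\mathbf d=0$. On the rest, $\phi\mapsto\frac12\cD_Y^{-1}\phi$ is a contracting homotopy. So the cohomology of $\mathbf d$ is $\Hom_B(H_D(X),H_D(Y))$.

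Now identify the complex with $\Hom_W(X,\wedge V\otimes Y)$. On $\wedge^pV\subset C(V)$, left multiplication by $c(v)$ is $c_-(v)$ and right multiplication is $(-1)^pc_+(v)$. Hence in degree $p$,
\[
(-1)^p\mathbf d\phi=\partial\phi+\partial'\phi,\qquad\partial'\phi=\sum_i\iota(\xi_i)(\wti\xi_i\phi+\phi\wti\xi_i),
\]
with $\partial$ as in Theorem \ref{t:chan}(1). Since $\partial$ raises the degree and $\partial'$ lowers it, the rank of $\partial+t\partial'$ is independent of $t\ne0$. Letting $t\to0$ gives $\operatorname{rank}\partial\le\operatorname{rank}\mathbf d$. Each cohomology has dimension equal to that of the complex minus twice the rank, and both claims follow.
\end{proof}

Proposition \ref{p:ext}, Proposition \ref{p:tempered}(2) and Theorem \ref{t:chan}(2) give the following.

\begin{corollary}\label{c:vanish}
Let $X$ be an irreducible discrete series module. Then $H_D(X)$ is a simple $B$-module of the first kind. If $Y\not\cong X$ is irreducible tempered, then $\Hom_B(H_D(Y),H_D(X))=0$.
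\end{corollary}

\subsection{The kernel of the global Dirac operator}

\begin{proposition}\label{p:kernel}
Let $M$ be a simple $B$-module. If $M$ is isomorphic to $H_D(X)$, up to parity, for an irreducible discrete series module $X$, then $\ker D_M\cong X$. This kernel is even or odd according to the parity of the isomorphism. For all other $M$, $\ker D_M=0$.
\end{proposition}

\begin{proof}
The space $K=\ker D_M$ is closed and $\bH$-stable, and $L=-\cc$ on it. Let $\phi=\ev_0:K\to M$ be evaluation at $0$, and let $\hat\phi:\cK(K)\to M$ be its $B$-linear extension. By \eqref{e:eval} we have $f=f^\phi_f$, so \eqref{e:coeff} gives $\hat\phi\cD_K=0$. It also follows from \eqref{e:eval} that $\phi(\bH f)=0$ only for $f=0$.

Let $z\in Z(\bH)$, and let $\chi(z)$ be the scalar by which $\zeta(z)$ acts on $M$. The bounded map $\hat\phi\circ(z-\chi(z))$ vanishes on $\im\cD_K$, since $z$ commutes with $\cD_K$. By Theorem \ref{t:vogan} it equals $\hat\phi a\cD_K$, so it also vanishes on $\ker\cD_K$. As $\cD_K$ is self-adjoint, the map is zero. Thus $f\mapsto(h\mapsto\phi(hf))$ embeds $K$ in $\Hom_\bC(\bH/\bH\ker\chi,M)$, and $K$ is finite-dimensional.

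Let $f\in K$ be a nonzero vector of weight $\nu$. Then $\phi(\bH f)=\bC[W]f(0)$, so $f(0)\ne0$. On $C_+$ we have $f=e^\nu f(0)$, and square integrability gives $\Re\nu(\om_j)<0$ for all $j$. So the unitary module $K$ is a direct sum of irreducible discrete series modules.

Let $X$ be such a module. For $\psi\in\Hom_W(X,M)$, the functions $f^\psi_u$ lie in $H^1$. By \eqref{e:eval} and \eqref{e:coeff}, the $\bH$-maps $X\to K$ are exactly the maps $u\mapsto f^\psi_u$ with $\hat\psi\cD_X=0$. Hence
\[
\Hom_\bH(X,\ker D_M)=\Hom_B(H_D(X),M),
\]
compatibly with parity. Now apply Corollary \ref{c:vanish}.
\end{proof}

\begin{remark}\label{r:COT}
The operators of \cite{COT} act on a space $\mathcal X_\om(M)$ of analytic functions, on which $W$ acts by integral-reflection operators $Q(w)$. For $f$ in that space, put $\check f(w^{-1}x)=w^{-1}(Q(w)f)(x)$ for $x\in C_+$. The function $\check f$ is continuous, because the integral term of $Q(s_\al)$ vanishes on $\al^\perp$. The map $f\mapsto\check f$ is an isometric $\bH$-embedding into $\cH^\infty$. Up to signs, it carries $D^\pm_E$ to the two halves of $D_{M_E}$. By the proof above, every element of $\ker D_{M_E}$ is of the form $\check f$, with $f(x)=\psi(e^xu)$. So the kernels in the two models agree. In particular $\ker D_E^+\oplus\ker D_E^-$ is irreducible or zero.
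\end{remark}

\subsection{Zero lies in the spectrum}

\begin{proposition}\label{p:zero}
For every simple $B$-module $M$, the operator $D_M$ is not invertible.
\end{proposition}

\begin{proof}
Let $\ep>0$ and $0\le\tau\le1$. Using the graded tensor product, consider
\[
Z_\tau=\sum_ic(\xi_i)\partial_i-\tau\Psi(x)+\ep c_+(x)\qquad\text{on }L^2(V,M\hat\otimes\wedge V).
\]
We have $Z_0^2=-\Delta+\ep^2|x|^2+\ep\sum_ic(\xi_i)c_+(\xi_i)$. So $Z_0$, and with it every $Z_\tau$, is self-adjoint with compact resolvent.

The $c(\xi_i)c_+(\xi_i)$ are commuting self-adjoint involutions whose joint eigenspaces all have dimension $\dim M$. Thus $\ker Z_0=e^{-\ep|x|^2/2}M'$, where $M'$ is the subspace on which $c_+(v)=c(v)$ for all $v$. Let $p:M'\to M$ take the component in $\wedge^0V$. On $M'$, a monomial in the $c_+(\xi_i)$ acts as plus or minus the same monomial in the $c(\xi_i)$. Hence $p$ is injective, and so bijective. It commutes with $W$, and $pc_-(v)=-pc_+(v)=-c(v)p$.

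Let $\mathfrak B$ be the algebra generated by $\la(W)$ and $c_-(V)$, and also by $\theta$ if $M$ is of the second kind. Each $Z_\tau$ supercommutes with $\mathfrak B$. Transporting by $p$, we see that only the scalars supercommute with $\mathfrak B$ on $\ker Z_0$.

Consider the graded Hilbert space of maps $\ker Z_0\to L^2(V,M\hat\otimes\wedge V)$ that supercommute with $\mathfrak B$. Composition with $Z_\tau$ is an odd self-adjoint Fredholm operator on it. Its index is independent of $\tau$ and equals $1$ at $\tau=0$. Hence $\ker Z_1\ne0$ for every $\ep>0$.

On the other hand $\Psi$ anticommutes with $c_+(x)$, so
\[
\|Z_1f\|^2\ge\|D_Mf\|^2-n\ep\|f\|^2.
\]
If $D_M$ were invertible, this would force $\ker Z_1=0$ for small $\ep$.
\end{proof}

\subsection{Existence of discrete series modules}

\begin{theorem}\label{t:regular}
Conditions (a), (b) and (c) of Theorem \ref{t:A} are equivalent.
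\end{theorem}

\begin{proof}
Proposition \ref{p:zero} shows that (b) implies (a).

Assume (c). Choose finitely many points $x_j\ne0$ and smooth functions $\chi_j$ on $V\setminus\{0\}$, homogeneous of degree zero, with $\sum\chi_j^2=1$. We may arrange that \eqref{e:split} holds with $x=x_j$ for all $y$ in the support of $\chi_j$. The constant $\Psi(x_j)$ anticommutes with $\sum c(\xi_i)\partial_i-\Psi_{x_j}$. So for $f\in H^1$ supported away from the origin,
\[
\|D_M\chi_jf\|\ge\|\Psi(x_j)\chi_jf\|\ge\delta\|\chi_jf\|
\]
with $\delta>0$ independent of $f$. Since $[D_M,\chi_j]=O(|x|^{-1})$, we obtain $\|D_Mf\|\ge\frac\delta2\|f\|$ for $f$ supported outside a large ball. With Rellich's lemma this gives (b).

Finally suppose that $M$ is not regular. Among the $x\ne0$ at which $\Psi(x)$ is singular on $M$, choose one with $R_x$ minimal. We may assume $x\in\overline C_+$, so that $R_x$ has a basis $I\subsetneq F$. Let $V_I$ be its span and $W_I$ its reflection group. The kernel of $\Psi(x)$ on $M$ is a nonzero module for $C(V_I)\rtimes W_I$. Let $M_I$ be a simple submodule.

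For small nonzero $y\in V_I$, the operator $\Psi(x+y)$ is invertible by minimality, and it acts on $M_I$ as $\Psi_x(y)$. So $M_I$ is regular for $(V_I,R_x)$. By what we have just proved and Proposition \ref{p:kernel}, $M_I$ is up to parity the Dirac cohomology of a discrete series module $X_I$ for $(V_I,R_x)$. If $I$ is empty, take $X_I=\bC$. By \eqref{e:square} and \eqref{e:split}, the Casimir element of $V_I$ acts on $X_I$ by the value of $\cc$ on $M$.

Let $V_I^\perp$ act on $X_I$ by zero. This makes $X_I$ a module for $\bH_I=\bC[W_I]\otimes S(V_\bC)$. Put $Y=\bH\otimes_{\bH_I}X_I$. The weights of $Y$ are the $w\nu$, where $\nu$ is a weight of $X_I$ and $w(I)\subset R^+$. Since $\Re\nu$ is a nonpositive combination of $I$, the module $Y$ is tempered.

No discrete series module $X$ is a composition factor of $Y$. Indeed, $\Hom_\bH(-,X)$ is exact on tempered modules by Theorem \ref{t:chan}(2). Moreover $\Hom_\bH(Y,X)=\Hom_{\bH_I}(X_I,X)=0$, because no weight of $X$ vanishes at $x$.

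On the other hand $\Hom_W(Y,M)=\Hom_{W_I}(X_I,M)\ne0$. So some composition factor $Y'$ of $Y$ has $\Hom_B(\cK(Y'),M)\ne0$. It is unitary by Proposition \ref{p:tempered}, and $\Omega$ acts on it by the value of $\cc$ on $M$. By \eqref{e:square}, $\Hom_B(H_D(Y'),M)\ne0$. Corollary \ref{c:vanish} and Proposition \ref{p:kernel} now give $\ker D_M=0$. Thus (a) implies (c).
\end{proof}

The proof also shows that every simple $B$-module occurs, up to parity, in the Dirac cohomology of an irreducible tempered module.

\section{Formal degrees}

\subsection{Schur orthogonality}
Let $X$ be an irreducible discrete series module. Using the Hilbert--Schmidt norm, define its formal degree by
\[
\fdeg(X)=(\dim X)^2\Big/\int_V\|\Phi(x)\|_{HS}^2\,dx.
\]
For $\phi\in\Hom_W(X,M)$, Schur's lemma shows that $\int\Phi(x)^*\phi^*\phi\,\Phi(x)\,dx$ is a scalar. Since $\Phi(x)^*=\Phi(-x)$, we have
\[
\int\Phi\Phi^*\,dx=\int\Phi^*\Phi\,dx=\frac{\dim X}{\fdeg(X)}.
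\]
Taking traces gives the orthogonality relation $\|f^\phi_u\|^2=\fdeg(X)^{-1}\|\phi\|_{HS}^2|u|^2$.

For a function $S$ of $D_M$ that decays rapidly, write $S(x,y)=\ev_xS\ev_y^*\in\End M$. This is the integral kernel of $S$, and it is continuous by Proposition \ref{p:model}(2). Let $\Pi$ be the projection onto $\ker D_M$. If this kernel is $X$, the orthogonality relation gives
\begin{equation}\label{e:fdeg}
\str\Pi(0,0)=\pm\fdeg(X),
\end{equation}
with the sign given by the parity of the kernel.

\subsection{The $L^2$-index theorem}

\begin{theorem}\label{t:index}
For every simple $B$-module $M$ and every $t>0$,
\[
\str\Pi(0,0)=\str e^{-tD_M^2}(0,0)=\PP_M(k).
\]
\end{theorem}

\begin{proof}
Write $D=D_M$. For $b>0$ put $S=\sgn(D)e^{-tD^2/2}1_{(0,b]}(D^2)$. This operator is odd and self-adjoint, and it commutes with $\bH$. By \eqref{e:eval}, $S(x,0)=\ev_0\Phi(x)S\ev_0^*$, and so $S(x,0)^*=S(-x,0)$. Therefore
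\[
\str S^2(0,0)=\int_V\str\big(S(-x,0)S(x,0)\big)\,dx.
\]
The integrand is an odd function of $x$, because $S(x,0)$ is an odd endomorphism of $M$. So the integral vanishes. Letting $b\to\infty$ gives the first equality.

Next, $e^{-tD^2}=e^{-t\cc}e^{-tL}$. By the trace theorem, $L+\Delta$ is bounded from $H^{3/4}$ to $H^{-3/4}$. As $t\to0$, the norm of $e^{t\Delta}$ in the opposite direction is $O(t^{-3/4})$. So the Duhamel series for $e^{-tL}$ converges. Its $m$-th term is
\[
(-2)^m\sum_{\beta_1,\dots,\beta_m>0}k_{\beta_1}\cdots k_{\beta_m}s_{\beta_1}\cdots s_{\beta_m}\int e^{tt_1\Delta}\delta_{\beta_1}e^{t(t_2-t_1)\Delta}\cdots\delta_{\beta_m}e^{t(1-t_m)\Delta}\,t^m\,dt_1\cdots dt_m,
\]
with the integral taken over $0<t_1<\dots<t_m<1$.

The kernel at $(x,y)$ of the product of operators inside the integral is the Euclidean heat kernel times the density at $0$ of a Gaussian vector. That vector is $(\ip{\beta_i}{z(tt_i)})_i$, where $z$ is the Brownian bridge from $x$ to $y$ in time $t$ with generator $\Delta$. Its covariance is $2t\ip{\beta_i}{\beta_j}\Sigma_{ij}$, where $\Sigma_{ij}=\min(t_i,t_j)-t_it_j$. Oppenheim's inequality for Hadamard products gives
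\[
\det(\ip{\beta_i}{\beta_j}\Sigma_{ij})\ge\det\Sigma=t_1(t_2-t_1)\cdots(1-t_m).
\]
Hence $\kappa(\beta_1,\dots,\beta_m)\le\pi^{(m+1)/2}/\Gamma(\frac{m+1}2)$, and the series of kernels converges uniformly in $(x,y)$. At $x=y=0$ the Gaussian vector is centered, and we find
\[
e^{-tL}(0,0)=(4\pi t)^{-n/2}\sum_{m\ge0}(-2)^m\Big(\frac t{4\pi}\Big)^{m/2}\sum_{\beta_1,\dots,\beta_m>0}\kappa(\beta_1,\dots,\beta_m)\,k_{\beta_1}s_{\beta_1}\cdots k_{\beta_m}s_{\beta_m}.
\]
A product $w$ of fewer than $n$ reflections fixes a unit vector $v$. It then commutes with the odd invertible operator $c(v)$, so $\str_M(w)=0$. Thus only the terms with $m\ge n$ contribute to the supertrace, and the limit as $t\to0$ is $\PP_M(k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Theorem \ref{t:regular} gives the equivalence of (a), (b) and (c). Proposition \ref{p:kernel}, formula \eqref{e:fdeg} and Theorem \ref{t:index} give the equivalence with (d), the formal degree and the parity. By Corollary \ref{c:vanish} and Proposition \ref{p:kernel}, the map $X\mapsto H_D(X)$ is inverse to $M\mapsto\ker D_M$.
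\end{proof}

\begin{example}
Let $M=C(V)\otimes\sgn$ and $\rho_k=\sum_{\al>0}k_\al\al$. For positive $k$, the kernel of $D_M$ is the Steinberg module, spanned by the $W$-symmetric function equal to $e^{-\ip{\rho_k}x}$ on $C_+$. Integrating its square gives
\[
\PP_M(k)=\frac{2^n|\det F|}{|W|}\prod_{j=1}^n\ip{\rho_k}{\om_j},
\]
where $|\det F|$ is the volume of the parallelepiped spanned by $F$. Both sides are polynomials, so this holds for all real $k$. Up to the grading operator, $\Psi(\om_j)$ acts on $M$ as right multiplication by the projection of $\rho_k$ to $\bR\om_j$. This exhibits the equivalence of (c) and (d) directly. In rank one $\kappa=\pi$, and \eqref{e:P} gives $\PP_M(k)=k$.
\end{example}

\section{Dirac induction ($K$-theoretic version)}

\subsection{Exponential weights}

\begin{lemma}\label{l:weights}
Let $a\in\cA$. For small $s\ge0$, the operator $a_s=e^{-sr}\la(a)e^{sr}$ extends to bounded maps $L^2\to H^1$ and $H^{-1}\to L^2$, which are norm continuous in $s$. Let $g:V\to\End M$ be bounded.
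\begin{enumerate}
\item If $g$ vanishes at infinity, then $ga_s$ and $a_sg$ are compact on $L^2$.
\item If $g$ is smooth and $W$-equivariant and its first derivatives vanish at infinity, then $[g,a_s]$ is compact on $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugation by the weight replaces $\nabla_v$ by $\nabla_v^s=\nabla_v+s\ip{\hat x}v$. By \eqref{e:rel}, it replaces $L$ by an operator $L_s:H^1\to H^{-1}$ that is polynomial in $s$. So $G_s=(L_s+\mu)^{-1}:H^{-1}\to H^1$ exists for small $s$. The generators of $\cA$ become $\la(w)G_s$ and $\nabla^s_vG_s=G_s\nabla^s_v$. This proves the first claim, and (1) follows from Rellich's lemma.

In (2) we have $[g,\la(w)]=0$ and $[g,\nabla_v^s]=-\partial_vg$. The latter is compact as a map $H^1\to L^2$ and as a map $L^2\to H^{-1}$. Hence $[g,L_s]$ and $[g,G_s]=-G_s[g,L_s]G_s$ are compact between the corresponding spaces, and (2) follows.
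\end{proof}

\subsection{The Dirac and dual Dirac classes}
We may form $\cK(A)=\wedge V\otimes A$ and its Dirac operator $\cD$, with $\bH$ acting on $A$ by unbounded left multipliers. The operator $-i\cD(-1)^{\deg}$ supercommutes with $B$. After conjugation by $i^{-\deg}$ we obtain the Hilbert $A$-module
\[
\cE_2=\wedge V\otimes A,\qquad\cD_A=-\sum_ic_-(\xi_i)\otimes\wti\xi_i,
\]
on which $c(v)\in B$ acts by $-ic_+(v)$ and $W$ acts diagonally. By \eqref{e:square},
\[
(\cD_A\pm i)^{-1}=(\cD_A\mp i)(1+\cc+L)^{-1}\in\End(\wedge V)\otimes A.
\]
So $\cD_A$ is regular and self-adjoint, with compact resolvent.

\begin{definition}
Let $\mathbf a\in KK(B,A)$ be the class of $(\cE_2,\cD_A)$, and let $\Ind_D$ be the Kasparov product with $\mathbf a$.
\end{definition}

The groups $K_0(B)$ and $K_1(B)$ of the graded algebra $B$ are free abelian on the simple modules of the first and second kind respectively, taken up to parity. For $M$ of the first kind, $\Ind_D(M)$ is the index of $\cD$ on $\Hom_B(M,\cK(A))$. Its rank in a tempered module $Y$ is thus the multiplicity of $M$ in the Dirac index of $Y$, as for the algebraic induction map of \cite[\S4]{COT}.

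Let $\cE_1=L^2(V,B)$, with the action $\la$ of $A$ and the right action of $B$. Let $\cF_1$ be left multiplication by $ic(\hat x)$. By Lemma \ref{l:weights} with $s=0$, this defines a class $\mathbf b\in KK(A,B)$.

\begin{proposition}\label{p:inj}
The class $\mathbf a\otimes_A\mathbf b\in KK(B,B)$ is invertible. In particular $\Ind_D$ is injective.
\end{proposition}

\begin{proof}
The class $\mathbf b$ is also given by the unbounded operator $ic(x)$. On $\cE_2\hat\otimes_A\cE_1=\wedge V\hat\otimes L^2(V,B)$, consider
\[
-\sum_ic_-(\xi_i)\nabla_{\xi_i}+ic(x).
\]
Its domain consists of the $f\in H^1$ with $|x|f\in L^2$. The two summands have bounded anticommutator, and $\nabla_v\la(a)$ and $[c(x),\la(a)]$ are bounded for $a\in\cA$. These facts give the domain, semiboundedness and connection conditions of \cite[Theorem 13]{Ku}, so this operator represents the product.

It depends on $k$ only through a bounded term, so we may set $k=0$. It is then the harmonic oscillator. As in the proof of Proposition \ref{p:zero}, projection to $\wedge^0V$ identifies its kernel with the right module $B$, on which each $c(v)$ acts from the left as $\pm c(v)$, with a fixed sign. The product is therefore the class of an automorphism of $B$.
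\end{proof}

\subsection{A weighted de Rham complex}
Let $\cE=\cE_1\hat\otimes_B\cE_2=L^2(V,\wedge V)\otimes A$. On it $\cF_1$ acts as $c_+(\hat x)$. Its localization at an irreducible tempered module $Y$ is $L^2(V,\wedge V\otimes Y)$. Identities and bounds for adjointable operators on $\cE$ can be checked in these localizations.

Let $\mathfrak K$ be the tensor product of the compact operators on $L^2(V,\wedge V)$ with $\bC[W]$, acting on $\cE$. We apply Lemma \ref{l:weights} with $M=\wedge V\otimes\bC[W]$. It defines operators $a_s$ on $\cE$, and the compact operators in that lemma become elements of $\mathfrak K$.

Letting $\wti\xi_i$ and $T_{\xi_i}(x)$ act on the factor $A$, define for $\ep>0$
\begin{gather*}
d=\sum_i\ee(\xi_i)\big(\partial_i-\wti\xi_i-T_{\xi_i}(x)\big),\qquad d_\ep=e^{-\ep r}de^{\ep r},\\
Q=Q_\ep=d_\ep+d_\ep^*=\sum_ic_-(\xi_i)\partial_i+\cD_A-\sum_ic_+(\xi_i)T_{\xi_i}(x)+\ep c_+(\hat x).
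\end{gather*}
After Fourier transform, the first two terms of $Q$ become the family $ic_-(p)+\cD_A$, $p\in V$. Its resolvents form a bounded continuous function with values in $\End(\wedge V)\otimes A$. The remaining terms are bounded. Hence $Q$ is regular and self-adjoint, and
\begin{equation}\label{e:loc}
\mathfrak K(Q-z)^{-1}\text{ and }(Q-z)^{-1}\mathfrak K\text{ consist of compact operators on }\cE.
\end{equation}

On $\wedge V$ we have $\ee(\al)s_\al=\ee(\al)$. So in each localization, $d$ is the operator $D_\gamma$ for $\gamma=\ee$, minus a constant $W$-equivariant matrix. By Proposition \ref{p:model}, $d$ and $d^*$ commute with $\la(\cA)$. Conjugating by the weight, we see that $a_s$ commutes with $d_s$ and with $d+d^*+sc_-(\hat x)$. Lemma \ref{l:weights} now gives
\begin{equation}\label{e:comm}
[Q,a_s]=[\ep c_+(\hat x)-sc_-(\hat x),a_s]\in\mathfrak K.
\end{equation}

\begin{lemma}\label{l:poincare}
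The map $J_\ep a=e^{-\ep r}\Phi(\cdot)a$ is an adjointable isomorphism from $A$ onto $\ker Q_\ep$. The rest of the spectrum of $Q_\ep$ is bounded away from $0$, locally uniformly in $\ep>0$.
\end{lemma}

\begin{proof}
We work in the localization at $Y$, with constants independent of $Y$. Since $\wti v$ is skew-adjoint, \eqref{e:dPhi} gives
\begin{equation}\label{e:transport}
\|\Phi(x)\Phi(y)^{-1}\|\le e^{C|x-y|}.
\end{equation}
Together with Proposition \ref{p:tempered}(1), this bounds $J_\ep^*J_\ep$ above and below.

By \eqref{e:dPhi}, $d_\ep$ is the ordinary exterior derivative conjugated by the locally Lipschitz function $U=e^{-\ep r}\Phi$. So $d_\ep$, on its maximal domain, defines a complex whose closed $0$-forms are $J_\ep Y$. The self-adjoint operator $Q$ is the sum of this differential and its Hilbert space adjoint. By Hodge theory it suffices to show that each closed $L^2$-form $f$ of degree $p\ge1$ has a primitive of norm at most $C\|f\|$.

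Let $\eta$ be a smooth probability density supported in the unit ball, and write $z=y+t(x-y)$. The averaged Poincar\'e homotopy \cite[\S4]{IL}, applied on large balls, gives $f=d_\ep f'$ with
\[
f'(x)=\int_V\eta(y)\int_0^1t^{p-1}U(x)U(z)^{-1}\iota(x-y)f(z)\,dt\,dy.
\]
We have $|z-tx|\le1$ and $\Phi(x)\Phi(tx)^{-1}=\Phi((1-t)x)$. Also $r(x)-r(z)\ge(1-t)|x|-2$. By \eqref{e:transport} and Proposition \ref{p:tempered}(1), the inner integrand is at most $Cm_t(x)|f(z)|$, where
\[
m_t(x)=(1+|x|)e^{-\ep(1-t)|x|/2}.
\]
For $t\le\frac12$, a change of variable in $y$ gives $\int\eta(y)|f(z)|\,dy\le C\|f\|$, and $m_t\le m_{1/2}\in L^2$.

For $t\ge\frac12$, fix $y$. We have $\int_{1/2}^1m_t(x)\,dt\le C$ and $m_t(x)\le Cm_t(z)$, and the substitution $x\mapsto z$ has bounded Jacobian. By the Cauchy--Schwarz inequality, the squared $L^2$-norm of this part is at most
\[
C\int_{1/2}^1\int_Vm_t(x)|f(z)|^2\,dx\,dt\le C\int_{1/2}^1\int_Vm_t(z)|f(z)|^2\,dz\,dt\le C\|f\|^2.\qedhere
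\]
\end{proof}

Let $\cP$ be the projection onto $\ker Q$, and put $\cF=\sgn Q$, so that $\cF^2=1-\cP$. Choose $0<\delta<1$ smaller than the spectral gap. Then
\begin{equation}\label{e:sgn}
\cF=\tfrac12\sum_\pm\sgn(Q\pm\delta),\qquad\sgn Q'=\frac1\pi\,\mathrm{p.v.}\!\int_\bR(Q'+it)^{-1}dt\quad(Q'=Q\pm\delta).
\end{equation}
By \eqref{e:loc} and \eqref{e:comm}, the commutator $[(Q'+it)^{-1},a_s]$ is compact, and its norm is $O(t^{-2})$. Hence $[\cF,a_s]$ is compact.

The operators $a_s\cP$ and $\cP a_s$ are also compact. Indeed, the form of $J_\ep$ shows that $\cP$ is the norm limit of $g\cP$, where $g$ runs over the indicator functions of large balls. Moreover $a_sg$ and $ga_s$ lie in $\mathfrak K$, and $\cP=i(Q+i)^{-1}\cP$, so \eqref{e:loc} applies.

Thus $(\cE,\la,\cF)$ is a Kasparov $(A,A)$-module. Its class is independent of $\ep>0$, because $\cF$ is norm continuous in $\ep$.

\begin{lemma}\label{l:product}
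This class is $\mathbf b\otimes_B\mathbf a$.
\end{lemma}

\begin{proof}
We take $\ep$ large and use the criterion of Connes--Skandalis \cite[Appendix A]{CS}. It requires that $\cF$ be a connection for the bounded transform of $\cD_A$, and that $\la(a)\{\cF,\cF_1\}\la(a)^*$ be positive modulo compact operators.

For homogeneous $\eta\in C_c^\infty(V,B)$, let $T_\eta:\cE_2\to\cE$ be the map $e\mapsto\eta\otimes e$. The operator $QT_\eta-(-1)^{\deg\eta}T_\eta\cD_A$ is bounded, and $\cD_A$ has compact resolvent. So the corresponding difference of resolvents at $it$ is compact, with norm $O(t^{-2})$. The connection condition follows by integration.

For $Q'=Q\pm\delta$ we compute
\[
\{Q',\cF_1\}=2\ep|\hat x|^2-2T_{\hat x}(x)\pm2\delta c_+(\hat x)+\sum_ic_-(\xi_i)c_+(\partial_i\hat x).
\]
For large $\ep$ this is the sum of a positive operator and a bounded function $g$ of compact support. With $R_t=(Q'+it)^{-1}$, formula \eqref{e:sgn} gives
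\[
\{\sgn Q',\cF_1\}=\frac1\pi\int_\bR R_t\{Q',\cF_1\}R_t^*\,dt.
\]
The operator $\la(a)R_tg=[\la(a),R_t]g+R_t\la(a)g$ is compact by \eqref{e:loc}, \eqref{e:comm} and Lemma \ref{l:weights}. This proves positivity.
\end{proof}

\subsection{Surjectivity}

\begin{proof}[Proof of Theorem \ref{t:B}]
In view of Proposition \ref{p:inj}, it suffices to show that $\mathbf b\otimes_B\mathbf a$ acts as the identity on $K_*(A)$. We treat $K_1(A)$. The same argument, with an additional real parameter, applies to $K_1(A\otimes C_0(\bR))=K_0(A)$.

Every class is represented by an invertible matrix $u=1+a$, where $a$ has entries in $\cA$. We suppress the matrix indices. Choose $\ep$ so small that $u_s=1+a_s$ is invertible for $0\le s\le\ep$, and use this $\ep$ to define $Q$, $\cF$ and $\cP$.

Let $\mathfrak D$ be the $C^*$-algebra of adjointable operators $b$ on $\cE$ that preserve the degree of forms and for which $[b,\cF]$, $b\cP$ and $\cP b$ are compact. The pair $(\cE,\cF)$ defines a homomorphism $\varphi:K_1(\mathfrak D)\to K_1(A)$. The $u_s$ form a path of invertible elements in $1+\mathfrak D$. So by Lemma \ref{l:product},
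\[
[u]\otimes\mathbf b\otimes\mathbf a=\varphi[\la(u)]=\varphi[u_\ep].
\]

The operator $u_\ep$ commutes with $d_\ep$. So does its inverse, which preserves $H^1$ because $u_\ep^{-1}=1-a_\ep u_\ep^{-1}$. Moreover \eqref{e:J} gives $G_\ep J_\ep=J_\ep G$, and therefore $u_\ep J_\ep=J_\ep u$.

Write $\cF=\cF_++\cF_+^*$, where the partial isometry $\cF_+$ is the phase of $d_\ep$ and raises the degree by one. Then
\[
\cE=\cP\cE\oplus\cE'\oplus\cE'',\qquad\cE'=\im\cF_+,\quad\cE''=\im\cF_+^*.
\]
The first two summands are the closed forms of degree zero and of positive degree. Both are preserved by $u_\ep^{\pm1}$. So $u_\ep$ is block triangular, with invertible diagonal blocks $u^0=J_\ep uJ_\ep^{-1}$, $u'$ and $u''$. As $u_\ep$ preserves degrees, it commutes with $\cF_+$ and $\cF_+^*$ modulo compact operators. Hence its off-diagonal blocks are compact, and $u_\ep$ is homotopic in $1+\mathfrak D$ to $u^0\oplus u'\oplus u''$.

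On $\cE''$ put $v=\cF_+^*u'\cF_+$ and $S=|Q|^{-1}$. Then $v-u''$ is compact, and $S$ is positive and bounded with dense range. The inverse of $d_\ep:\cE''\to\cE'$ is $S\cF_+^*$, so the relation $d_\ep u_\ep=u_\ep d_\ep$ gives $u''S=Sv$. For $0<\tau<\infty$ we therefore have invertible operators
\[
(S+\tau)v(S+\tau)^{-1}=u''+(v-u'')\,\tau(S+\tau)^{-1}.
\]
They are compact perturbations of $u''$. They converge in norm to $v$ as $\tau\to\infty$. They converge in norm to $u''$ as $\tau\to0$, since $\tau(S+\tau)^{-1}\to0$ strongly and $v-u''$ is compact. Thus $u_\ep$ is homotopic to $u^0\oplus u'\oplus v$.

The operator $u'\oplus v$ commutes with $\cF$ on $\cE'\oplus\cE''$, where $\cF^2=1$. It is degenerate and contributes zero to $\varphi$. The summand $\cP\cE\cong A$ is even and $\cF$ vanishes on it, so $u^0$ contributes $[u]$. Hence $\varphi[u_\ep]=[u]$.
\end{proof}

\end{document}
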